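# Tame Galois realizations of symplectic groups and the middle convolution

Claude

*Autonomous unpublished manuscript*

**Abstract.** We realize infinitely many non-abelian finite simple groups as Galois groups of tamely ramified extensions of $\mathbb Q$ which are all unramified outside one finite set of primes. The groups are symplectic groups of unbounded rank. They arise from convolutions of the local systems in a Golod–Shafarevich tower over $\mathbb Q(x)$. Wild ramification at the coefficient prime is excluded by forcing superspecial reduction, and a uniform version of Hilbert's irreducibility theorem specializes all the groups at a single point.

## Introduction

For a squarefree integer $N$, let $\pi_1^{\rm t}(\mathbb Z[1/N])$ be the Galois group of the maximal tamely ramified extension of $\mathbb Q$ which is unramified at the finite primes not dividing $N$. The determination of its finite quotients is the inverse Galois problem with prescribed tame ramification, see Harbater [Ha2]. By the theorem of Golod and Shafarevich, this group can have infinite pro-$p$ quotients. We show that it can have infinitely many non-abelian simple quotients.

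Dettweiler [De] and Dettweiler and Reiter [DR] use the middle convolution to realize special linear groups of large rank over $\mathbb Q(t)$. Two obstacles appear if one wants to prescribe the ramification of such realizations. First, Hilbert's theorem provides a separate specialization for each group, so the ramified primes vary. Second, cohomology with coefficients in $\mathbb F_\ell$ is usually wildly ramified at $\ell$. Wild ramification is also allowed in the conjecture of Roberts and Venkatesh [RV] on alternating and symmetric groups with fixed ramified primes. We overcome both obstacles:

**Theorem I.** *Let $\ell\equiv\pm3 \bmod 8$ be a sufficiently large prime. There exist a squarefree integer $N$, an even integer $e$, integers $2\le g_1<g_2<\cdots$, powers $q_j$ of $\ell^2$, and Galois extensions $L_j/\mathbb Q$ with*
$$\operatorname{Gal}(L_j/\mathbb Q)\simeq \mathrm{PSp}_{2g_j}(\mathbb F_{q_j})\qquad(j=1,2,\dots)$$
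*such that every $L_j$ is tamely ramified, is unramified at the finite primes not dividing $N$, and has all its ramification indices dividing $e$.*

In particular, all the $L_j$ have root discriminant less than $N$, and every finite group is a subquotient of $\pi_1^{\rm t}(\mathbb Z[1/N])$. Abhyankar's lemma then gives:

**Theorem II.** *The number field $K=\mathbb Q\big((-N)^{1/e}\big)$ has an everywhere unramified Galois extension with group $\prod_j\mathrm{PSp}_{2g_j}(\mathbb F_{q_j})$.*

Leshin [Le] asks whether a fixed number field can have unramified extensions with group $A_n$ for infinitely many $n$. Theorem II settles the corresponding question for symplectic groups.

The specialization is carried out by the next result. Here $\mathbb Z_S$ denotes $\mathbb Z$ with the primes in $S$ inverted.

**Theorem III.** *Let $\Theta\subset\mathbb Q^\times$ be finite. Let $S$ be a finite set of primes which contains all $p\le2|\Theta|$, such that $\Theta\subset\mathbb Z_S$ and the differences of distinct elements of $\Theta$ are units of $\mathbb Z_S$. Let $m\geq 1$ satisfy $m>v_p(\theta)$ for all $p\in S$ and $\theta\in\Theta$. Then infinitely many integers $t_0$ divisible by $\prod_{p\in S}p^m$ have the following property. The specialization $t\mapsto t_0$ preserves the Galois group of every finite Galois extension of $\mathbb Q(t)$ which is*

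1. *étale over $\mathbb Z_S\big[t,\prod_{\theta}(t-\theta)^{-1}\big]$, and*
2. *tamely ramified at the $p$-adic Gauss valuation in the variable $t/p^m$, for each $p\in S$.*

Let us outline the proof of Theorem I. In Section 2 we construct an infinite tower of $2$-group covers of $\mathbb P^1_{\mathbb Q}$ with fixed branch points, which splits outside small discs over $\mathbb Q_2$ and over $\mathbb Q_\ell$. In Section 3 we convolute its local systems with quadratic Kummer sheaves and prove that the monodromy modulo $\ell$ is the full symplectic group.

The central step is Section 4.3. The Kummer sheaves are placed so that all the occurring Prym varieties have good reduction at $\ell$, with special fibre related by an étale isogeny to a power of the Jacobian of $w^2=x^\ell-x$. This curve is superspecial, which makes the $\ell$-torsion tame. Theorem III is proved in Section 5, and Theorems I and II in Section 6.

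Several ingredients have precedents. Infinite $2$-towers of curves over $\mathbb Q$ with a completely split point were obtained from the Golod–Shafarevich inequality by Chenal [Ch] and by Keller and Pagano [KP]. Section 2 is a variant with local conditions, imposed by Harbater's patching [Ha1]. Bounding inertia by relations of high depth is an idea of Hajir, Maire and Ramakrishna [HMR]. The use of unipotent elements in Section 3 is modelled on Prym representations [Lo], and the tameness of supersingular torsion goes back to Serre [Se]. Theorem III is related to the $G$-function approach to Hilbert's theorem [Dè] and to the arithmetic Lefschetz theorems of Ihara, Bost and Charles, see [BC].

## 1 Preliminaries

We fix the notation and collect the group theory needed later.

### 1.1 Covers.

We write $G_k$ for the absolute Galois group of a field $k$. A *$G$-cover* of $\mathbb P^1_k$ is a geometrically connected smooth projective curve over $k$ which is Galois over $\mathbb P^1_k$ with group $G$.

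Let $k$ be a complete non-archimedean field. Consider finitely many pairwise disjoint closed discs $\Delta_i=\{|x-c_i|\le\rho_i\}$ and set $\Delta_i^\circ=\{|x-c_i|<\rho_i\}$. Their *exterior* is the geometrically connected affinoid $U=\mathbb P^1\setminus\bigcup\Delta_i^\circ$. A $G$-cover is called *paired* with respect to these discs if it splits completely over $U$, its nontrivial inertia groups have order $2$, and each $\Delta_i^\circ$ contains exactly two branch points.

We use Abhyankar's lemma in the following form [SGA1, XIII.5.3]. Let $R$ be a strictly henselian regular local ring and let $\pi$ be a member of a regular system of parameters. Then a connected finite étale $R[1/\pi]$-algebra which is tame along $\pi$ is obtained by adjoining a root $\pi^{1/b}$.

### 1.2 Pro-$2$ groups.

Let $d(\Gamma)$ and $r(\Gamma)$ denote the generator rank and the relation rank of a pro-$2$ group $\Gamma$.

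**1.2.1 Lemma.** *Suppose that $3\le d(\Gamma)<\infty$ and $r(\Gamma)<d(\Gamma)^2/4$. Let $\gamma_1,\dots,\gamma_c\in\Gamma$. For large $h$, the quotient of $\Gamma$ by the relations $\gamma_i^{2^h}=1$ is infinite.*

**Proof:** The new relations have depth at least $2^h$ in the Zassenhaus filtration. By the Golod–Shafarevich–Vinberg inequality (see [HMR]), the quotient is infinite if
$$1-d(\Gamma)\tau+r(\Gamma)\tau^2+c\,\tau^{2^h}<0$$
for some $\tau\in(0,1)$. Take $\tau=2/d(\Gamma)$. $\square$

**1.2.2 Lemma.** *Let $\Gamma$ be an infinite pro-$2$ group generated by finitely many involutions, all of whose open subgroups have finite abelianization. Then the irreducible characters of its finite quotients with Frobenius–Schur indicator $+1$ have unbounded degree.*

**Proof:** Suppose that the degrees are at most $n$. Let $H$ be the intersection of the finitely many open subgroups of index at most $n$. Irreducible representations of $2$-groups are monomial, so the characters in question factor through the finite group $\Gamma/[H,H]$. Let $c$ be the sum of their degrees.

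By the Frobenius–Schur formula, each finite quotient of $\Gamma$ contains at most $c$ involutions. Hence each generating involution has an open centralizer. The centre of $\Gamma$ is therefore an open abelian subgroup, and so it is finite. This contradicts the infinitude of $\Gamma$. $\square$

### 1.3 Transvections.

**1.3.1 Lemma.** *Let $M$ be a symplectic space over a finite field $F$ of odd order. Let $\mathcal T\subset M\setminus\{0\}$ be a spanning set which is connected under the relation of non-orthogonality. Then the maps $z\mapsto z+\lambda\langle z,v\rangle v$, for $v\in\mathcal T$ and $\lambda\in F$, generate $\mathrm{Sp}(M)$.*

**Proof:** A nonzero invariant subspace contains one element of $\mathcal T$, hence all of them. So the group is irreducible. By McLaughlin [Mc], an irreducible group generated by full transvection groups over $F\neq\mathbb F_2$ is a special linear or a symplectic group. $\square$

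## 2 A tower of covers of the projective line

This section provides the covers with finite monodromy which enter the convolution. From now on, $\ell\equiv\pm3\bmod 8$ is a sufficiently large prime.

### 2.1 The branch points.

Let $d=\lfloor\ell/4\rfloor$ and let $\mu$ be the power of $2$ with $16\ell\le\mu<32\ell$. Let $A\subset\{1,\dots,\ell\}$ consist of the representatives of $2\mu,4\mu,\dots,2d\mu$ modulo $\ell$. Set
$$Z_0=A\cup(A+\mu),\qquad B_0=Z_0\cup(Z_0+\ell)\subset[1,34\ell].$$
The $2d$ elements of $Z_0$ are distinct modulo $\ell$, and $|B_0|=4d$. For each $v\in\{2,\ell\}$ we consider $2d$ pairwise disjoint $v$-adic discs, each containing two points of $B_0$:

- For $v=2$, the discs $|x-c|\le|\mu/8|$ with $c\in A\cup(A+\ell)$. They contain $c$ and $c'=c+\mu$.
- For $v=\ell$, the discs $|x-c|\le|\ell|^{1/2}$ with $c\in Z_0$. They contain $c$ and $c'=c+\ell$.

Let $U_v$ be their exterior. In both cases the binomial series gives a square root of $(x-c')/(x-c)$ on $U_v$.

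### 2.2 The tower.

Let $\Pi$ be the maximal pro-$2$ quotient of $\pi_1(\mathbb P^1_{\bar{\mathbb Q}}\setminus B_0,\infty)$. It is free of rank $4d-1$. Let $\Phi$ be the free pro-$2$ product of $2d$ groups $\langle s_i\rangle$ of order $2$. Fix embeddings $\bar{\mathbb Q}\subset\mathbb C_v$.

**2.2.1 Lemma.** *For $v\in\{2,\ell\}$ there is a surjection $\eta_v:\Pi\to\Phi$ which maps the inertia groups at the two points in the $i$-th disc onto conjugates of $\langle s_i\rangle$, and such that every finite cover factoring through $\eta_v$ splits over $U_v\otimes\mathbb C_v$. Its kernel is normally generated by $4d-1$ elements.*

**Proof:** Let $Q$ be a finite quotient of $\Phi$ in which all $s_i$ are nontrivial. Over the $i$-th disc, induce the double cover $w^2=(x-c')/(x-c)$ from $\langle s_i\rangle$ to $Q$. Glue these covers to $Q\times U_v$ using the above square roots.

The result is connected, since the $s_i$ generate $Q$. It is algebraic by rigid GAGA, and it has a distinguished point over $\infty$. The construction is compatible with change of $Q$, so it defines $\eta_v$. By the five-term exact sequence, the number of normal generators of the kernel is $d(\Pi)-d(\Phi)+r(\Phi)=4d-1$. $\square$

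**2.2.2 Theorem.** *There is a regular Galois extension of $\mathbb Q(x)$ whose group $\Gamma$ is a pro-$2$ group with the following properties:*

1. *The branch set is $B_0$. The inertia groups have order $2$ and are not contained in the Frattini subgroup.*
2. *For $v\in\{2,\ell\}$, every finite subcover splits completely over $U_v$, over the field $\mathbb Q_v$.*
3. *For $p>34\ell$, every finite subcover extends to an étale cover of $\mathbb P^1_{\mathbb Z_p}\setminus B_0$.*
4. *$d(\Gamma)\ge d$ and $r(\Gamma)<d^2/4$.*
5. *Every open subgroup of $\Gamma$ has finite abelianization.*

**Proof:** Let $S_0$ be the set of primes up to $34\ell$. The base point $\infty$ defines an action of $G_{\mathbb Q}$ on $\Pi$. It is trivial on the Frattini quotient, so its image is a pro-$2$ group. By Grothendieck's specialization theorem it is unramified at the finite primes outside $S_0$. The maximal elementary abelian $2$-extension of $\mathbb Q$ with this property is $\mathbb Q(\sqrt{-1},\sqrt p:p\in S_0)$. Hence the image is generated by $|S_0|+1$ elements $\sigma_i$.

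Let $\eta:\Pi\to\Gamma$ be the quotient by $\ker\eta_2$, by $\ker\eta_\ell$, and by the relations $\sigma_i(\gamma)=\gamma$, where $\gamma$ runs through a basis of $\Pi$. Then $\eta\circ\sigma=\eta$ for all $\sigma\in G_{\mathbb Q}$. So $\eta$ extends to $\Pi\rtimes G_{\mathbb Q}$, trivially on the second factor. This defines a regular $\Gamma$-extension of $\mathbb Q(x)$ in which $\infty$ splits completely.

For $a\in A$, consider the quadratic character of $\Pi$ ramified exactly at $a,\ a+\ell,\ a+\mu,\ a+\ell+\mu$. It is Galois invariant, and it factors through both $\eta_2$ and $\eta_\ell$. These $d$ characters are independent, which gives (1) and $d(\Gamma)\geq d$. By Chebyshev's estimate,
$$r(\Gamma)\le(4d-1)(|S_0|+3)=O(\ell^2/\log\ell).$$
This proves (4).

A cover of $U_v$ which splits over $\mathbb C_v$ and has a split rational fibre is split. This gives (2). For $p\notin S_0$, the specialization theorem extends each geometric subcover over the strict henselization of $\mathbb Z_p$. The fibre of the extension over $\infty$ is split, so its generic fibre is our cover. This gives (3).

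If (5) fails, then some open subgroup maps onto $\mathbb Z_2$. Since inertia groups are finite, the Tate module of the Jacobian of the corresponding curve over $\mathbb Q$ then has a quotient $\mathbb Z_2$ with trivial Galois action. This contradicts Weil's theorem on Frobenius eigenvalues. $\square$

### 2.3 A dihedral cover.

The next cover brings $\sqrt2$ into the coefficient field. This will make the multipliers of our representations squares.

Let $D$ be the dihedral group of order $16$ and let $\iota$ be its central involution. Fix distinct $\lambda_1,\lambda_2\in\mathbb F_\ell$ which are not residues of elements of $Z_0$.

**2.3.1 Proposition.** *There is a $D$-cover of $\mathbb P^1_{\mathbb Q}$, given by $\varphi_D:G_{\mathbb Q(x)}\to D$, whose branch set $B_1$ consists of four points of $\mathbb A^1(\mathbb Q)$, whose inertia groups are generated by non-central involutions, and which has the following properties:*

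1. *Over $\mathbb Q_2$ it is paired with respect to two discs which are disjoint from the $2$-adic discs of Section 2.1.*
2. *On the decomposition group of the Gauss valuation of $\mathbb Q_\ell(x)$, the map $\varphi_D$ takes values in $\langle\iota\rangle$. There it is the Kummer character of a unit whose residue is a constant multiple of $(x-\lambda_1)/(x-\lambda_2)$.*

**Proof:** Let $E'$ be an elliptic curve with a rational point $P$ of order $8$, such that $E=E'/\langle P\rangle$ has rational $2$-torsion. Then $E'\to E/\{\pm1\}\simeq\mathbb P^1$ is a $D$-cover with four rational branch points and the required inertia. The involution $\iota$ is translation by $4P$.

Consider the modular curve classifying $(E',P)$ together with a point of order $2$ of $E$ outside the image of $E'[2]$. Geometrically it is the modular curve for the torsion group $\mathbb Z/2\times\mathbb Z/8$, which has genus $0$ [Ku]. It has the $\mathbb Q((s))$-point $(\mathbb G_m/s^{16\mathbb Z},s^2,s)$, so it is rational. By weak approximation we may choose $(E',P)$ over $\mathbb Q$ with the following Tate uniformizations:

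- Over $\mathbb Q_2$: $E'=\mathbb G_m/u^{8\mathbb Z}$ and $P=u$, with $v_2(u)=8$. Then $E=\mathbb G_m/u^{\mathbb Z}$.
- Over $\mathbb Q_\ell$: $E'=\mathbb G_m/(-u^4)^{\mathbb Z}$ and $P=u$, with $v_\ell(u)=4$. Then $E=\mathbb G_m/u^{2\mathbb Z}$, and the isogeny is squaring.

In both cases the period of $E$ has valuation $8$. Let $\zeta$ be the multiplicative coordinate of $E$ and let $X$ be Tate's coordinate on $E/\{\pm1\}$. On the annulus $1\le v(\zeta)\le3$ one has $|X/\zeta-1|<1$. So $X$ maps this annulus isomorphically onto the annulus $1\le v(X)\le3$.

Over $\mathbb Q_2$ the annulus lifts to $E'$. Hence the cover is paired with respect to the discs $v(X)\le1$ and $v(X)\ge3$. Over $\mathbb Q_\ell$ the cover of the annulus is induced from the $\langle\iota\rangle$-cover given by $\sqrt{\zeta/\ell^2}$.

Thus (1) holds for a suitable coordinate over $\mathbb Q_2$, and (2) holds for a suitable $\mathrm{PGL}_2(\mathbb Z_\ell)$-transform of $X/\ell^2$. Both conditions on the coordinate are open, so weak approximation for $\mathrm{PGL}_2$ gives a coordinate $x$ over $\mathbb Q$ satisfying both. $\square$

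## 3 The convolution and its monodromy

We now attach symplectic local systems to the tower and determine their images.

### 3.1 The local systems.

Let $B=B_0\cup B_1$ and let $r=\ell-1-2d$. This is an even number, and $r\ge6$. Let $\mathcal O$ be the variety of $r$-tuples $y=(y_1,\dots,y_r)$ of distinct points of $\mathbb A^1\setminus B$. For $y\in\mathcal O(k)$, let $\chi_y:G_{k(x)}\to\langle\iota\rangle$ be the Kummer character of
$$\prod_{z\in Z_0}(x-z)\prod_{i=1}^r(x-y_i).$$
This polynomial is monic of even degree, so $\chi_y$ is trivial at $\infty$.

Let $\Gamma_0$ be a finite quotient of $\Gamma$ by a subgroup of the Frattini subgroup, given by $\varphi_0:G_{\mathbb Q(x)}\to\Gamma_0$. Set $G=\Gamma_0\times D$. The homomorphism $(\varphi_0,\varphi_D\chi_y)$ defines a cover
$$Y_y\longrightarrow\mathbb P^1_k .$$
Its inertia groups at the $y_i$ equal $\langle\iota\rangle$. Those at the $4d+4$ points of $B$ are generated by involutions different from $\iota$. The inertia groups span the Frattini quotient of $G$, so $Y_y$ is a $G$-cover. The quotient $Y_y/\langle\iota\rangle$ and the fibre over $\infty$ do not depend on $y$.

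Let $V_0$ be an irreducible $\bar{\mathbb F}_\ell$-representation of $\Gamma_0$ with a nonzero invariant symmetric form. Let $V$ be its tensor product with a faithful two-dimensional representation of $D$. We realize $V$ over the field $F$ generated by its traces.

Then $V$ is absolutely irreducible and has a nondegenerate invariant symmetric form $(\ ,\ )$. The element $\iota$ acts as $-1$, and $\mathbb F_\ell[G]\to\operatorname{End}_F(V)$ is onto. Since $\sqrt2\in F$ and $\ell\equiv\pm3\bmod8$, we have $\mathbb F_{\ell^2}\subseteq F$.

Let $J_y$ be the Jacobian of $Y_y$. The spaces
$$M_y=\operatorname{Hom}_G\big(V,\,J_y[\ell]\otimes F\big)$$
form an étale local system $\mathcal M$ on $\mathcal O$. Up to a Tate twist, $M_y$ is the parabolic cohomology of the local system defined by $V$. In each variable $y_i$ separately, $\mathcal M$ is therefore a middle convolution with a quadratic Kummer sheaf in the sense of [De].

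The Weil pairing induces a symplectic form on $M_y$ by the rule
$$\langle z(v),z'(v')\rangle=(v,v')\langle z,z'\rangle .$$
The group $\pi_1(\mathcal O)$ preserves it up to the cyclotomic character. The values of this character lie in $\mathbb F_\ell^\times$, so they are squares in $F$. Hence **the projective image of $\pi_1(\mathcal O)$ is contained in $\mathrm{PSp}(M_y)$.**

### 3.2 The geometric monodromy.

**3.2.1 Theorem.** *The geometric monodromy group $\mathcal G$ of $\mathcal M$ is the full symplectic group, and $\operatorname{rk}\mathcal M\ge4\dim V$.*

**Proof:** Fix $y\in\mathcal O(\mathbb C)$. Write $Y=Y_y(\mathbb C)$, $H=H_1(Y,F)$ and $M=\operatorname{Hom}_G(V,H)$. A pure braid in $\mathbb C\setminus B$ acts through the lift to $Y$ of the associated homeomorphism which is the identity over $\infty$. This lift commutes with $G$.

For $c\in H$, define $e_c:V\to M$ by $\langle z,e_cv\rangle=\langle z(v),c\rangle$. For a linear map $f:V\to M$, define $f^*:M\to V$ by $(f^*z,v)=\langle z,fv\rangle$. Let $\kappa=|G|/\dim V\in\mathbb F_\ell^\times$. One has $e_{gc}=e_cg^{-1}$, and Schur's orthogonality relations give
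$$\langle e_{c'}v,e_cw\rangle=\kappa^{-1}\sum_{g\in G}\langle c',gc\rangle(v,gw).\tag{3.2.1}$$
They also show that the map $h\mapsto\sum_g\langle h,gc\rangle gc$ induces $\kappa e_ce_c^*$ on $M$.

By an *arc* we mean an embedded path in $\mathbb C\setminus B$ which joins two of the $y_i$ and avoids the others. Its preimage in $Y$ consists of $|G|/2$ disjoint circles, each reversed by $\iota$. Let $c$ be the class of one of them. The full twist about the arc acts on $H$ by $h\mapsto h\pm\sum_g\langle h,gc\rangle gc$. Hence $1\pm\kappa e_ce_c^*\in\mathcal G$.

*Step 1: a subgroup $\mathrm{Sp}_4(\mathbb F_\ell)$.* Extend a given arc $\alpha_1$ to an embedded chain $\alpha_1,\dots,\alpha_4$. Choose circles $c_i$ above these arcs such that consecutive ones meet, and put $e_i=e_{c_i}$. By (3.2.1),
$$e_i^*e_j=\pm2\kappa^{-1}\quad\text{if }|i-j|=1,\qquad e_i^*e_j=0\quad\text{otherwise.}$$
So the $e_i$ identify $V\otimes_{\mathbb F_\ell}\mathbb F_\ell^4$ with a nondegenerate subspace of $M$. This proves the rank estimate.

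The four twists act trivially on the orthogonal complement, and they act by transvections on the factor $\mathbb F_\ell^4$. By Lemma 1.3.1 they generate $1\otimes\mathrm{Sp}_4(\mathbb F_\ell)$.

*Step 2: transvections of $M$.* For $a\in\operatorname{End}_F(V)$ with adjoint $a^t$, set
$$u(a)=1+e_1ae_4^*+e_4a^te_1^* .$$
Then $u(a+a')=u(a)u(a')$. The element $u(1)$ lies in the subgroup of Step 1.

Move the whole arc $\alpha_1$ around a loop avoiding $B$, $\alpha_4$ and the remaining $y_i$. This isotopy lifts to $Y/\langle\iota\rangle$, which is unramified outside $B$. The resulting braid therefore sends $c_4$ to $\pm c_4$ and $c_1$ to $\pm gc_1$, where $g\bmod\iota$ is the monodromy of the loop. Every class in $G/\langle\iota\rangle$ occurs.

This braid conjugates $u(1)$ to $u(\pm g^{-1})$. Since $G$ spans $\operatorname{End}_F(V)$ over $\mathbb F_\ell$, all the $u(a)$ lie in $\mathcal G$.

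Some element of $1\otimes\mathrm{Sp}_4(\mathbb F_\ell)$ fixes $e_1$ and sends $e_4$ to $e_4+e_1$. It conjugates $u(a)$ to
$$u(a)\big(1+e_1(a+a^t)e_1^*\big).$$
Taking $a=\frac\lambda2(v,\cdot)\,v$, we see that $\mathcal G$ contains $z\mapsto z+\lambda\langle z,e_1v\rangle e_1v$ for all $v\in V$ and $\lambda\in F$.

*Step 3: generation.* Join $y_1,\dots,y_r$ by an embedded chain. Add arcs from $y_1$ to $y_2$ until each face of the resulting plane graph is a disc containing at most one point of $B$. The preimages of the faces are unions of discs. So the homology of the preimage of the graph maps onto $H$.

Applying $1-\iota$, we see that the circles above the edges span the $(-1)$-eigenspace of $\iota$ in $H$. Hence the corresponding subspaces $e_c(V)$ span $M$.

If two edges share exactly one endpoint, their subspaces are perfectly paired, by (3.2.1). Any two edges are linked by a sequence of such pairs. So the nonzero vectors in these subspaces form a set which is connected under non-orthogonality. Step 2 and Lemma 1.3.1 now give $\mathcal G=\mathrm{Sp}(M)$. $\square$

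### 3.3 Restriction to a line.

We consider points $a\in\mathcal O(\mathbb Q)$ with the following properties:

- There are $r/2$ closed $2$-adic discs with centres $a_{2i-1}$ and radii $\rho_i\in|\mathbb Q_2^\times|$, disjoint from each other and from those of Sections 2.1 and 2.3, such that $|a_{2i}-a_{2i-1}|_2\le|8|_2\,\rho_i$.
- The numbers $a_1,\dots,a_{r-1}$ are $\ell$-integral. Their residues, those of $Z_0$, and $\lambda_1,\lambda_2$ exhaust $\mathbb F_\ell$. Moreover, $v_\ell(a_r)=-2$.

The second condition can be met because $(r-1)+2d+2=\ell$. By weak approximation, such points are Zariski dense.

By Zariski's theorem on generic line sections, we can therefore fix such a point $a$ and a vector $b\in\mathbb Q^r$ for which
$$y(t)=a+bt:\ \mathbb A^1\setminus\Theta\longrightarrow\mathcal O$$
is surjective on geometric fundamental groups. Here $\Theta$ is the finite set of $t$ with $y(t)\notin\mathcal O$. It is contained in $\mathbb Q^\times$, since $\mathcal O$ is a complement of rational hyperplanes. None of these choices depends on $\Gamma_0$ or $V_0$.

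**3.3.1 Corollary.** *The projective representation attached to the pullback of $\mathcal M$ realizes $\mathrm{PSp}(M)$ regularly over $\mathbb Q(t)$.* $\square$

## 4 Tameness

Here we determine the action of inertia on $J_y[\ell]$. Throughout this section, $k\supseteq\mathbb Q_p$ is a complete discretely valued field, $y\in\mathcal O(k)$, $Y=Y_y$, $J=J_y$ and $n=|G|$. The residue field may be imperfect, since we shall apply the results to Gauss valuations.

For $p=2$, we call $y$ *close to $a$* if $|y_j-a_j|\le|8|\rho_i$ for $j=2i-1,2i$ and all $i$. For $p=\ell$, we call it close to $a$ if $|y_j-a_j|<1$ for all $j$.

### 4.1 Primes not dividing $2\ell$.

Let $p\nmid2\ell$. Let $\mathcal P$ be a regular semistable model of $\mathbb P^1_k$ in which the points of $B\cup\{y_1,\dots,y_r\}$ extend to disjoint sections.

**4.1.1 Proposition.** *Let $2^h$ be a multiple of the ramification indices of $Y\to\mathbb P^1$ at the generic points of the special fibre of $\mathcal P$. Then the inertia group of $k$ acts on $J[\ell]$ through a group of order dividing $2^h\ell$. In particular, it acts tamely.*

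**Proof:** Adjoin a $2^h$-th root of a uniformizer. By Abhyankar's lemma, the normalization of $\mathcal P$ in $Y$ becomes étale over the generic points of the special fibre. A Galois cover of degree prime to $p$ of a marked semistable curve with this property is admissible, hence semistable, see [Sa] and [Li, §10.4].

The inertia group of the extended field then acts through its procyclic pro-$\ell$ quotient, and a generator $\tau$ satisfies $(\tau-1)^2=0$ [SGA7, IX]. So $\tau^\ell=1$ on $J[\ell]$. $\square$

### 4.2 The prime $2$.

**4.2.1 Proposition.** *Let $p=2$, let $k$ contain no primitive $\ell$-th root of unity, and let $y$ be close to $a$. Then inertia acts on $J[\ell]$ through a group of order dividing $\ell$.*

**Proof:** Let $\Delta_1,\dots,\Delta_s$ be all the $2$-adic discs of Sections 2.1, 2.3 and 3.3, and let $U$ be their exterior. The covers given by $\varphi_0$ and $\varphi_D$ split over $U$. The set $Z_0\cup\{y_1,\dots,y_r\}$ is a union of pairs belonging to these discs, so $\chi_y$ splits over $U$ by the binomial series. Thus $Y$ is paired. By the Riemann–Hurwitz formula, its genus is $g=1+n(s-2)/2$.

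Cover $Y^{\rm an}$ by the preimages of $U$ and of the $\Delta_i$. The preimage of $U$ has $n$ components. The preimage of each $\Delta_i$ has at most $n/2$ geometric components, since these are ramified. The overlaps have $sn$ components in total.

Assigning an element of $\mathbb Z/\ell$ to each component of the overlaps glues the trivial $\mathbb Z/\ell$-torsors to a torsor on $Y^{\rm an}$. By GAGA it is algebraic over $k$. It is geometrically trivial only if the assignment is a coboundary. So $H^1(Y_{\bar k},\mathbb F_\ell)$ contains a subspace $I$ with trivial Galois action and
$$\dim I\ \ge\ sn-(n+sn/2-1)=g.$$

The cup product takes values in $\mathbb F_\ell(-1)$, which has no nonzero invariants. Hence $I$ is isotropic, $I=I^\perp$, and $H^1/I\simeq\mathbb F_\ell(-1)^g$. Inertia acts trivially on both $I$ and $H^1/I$. Its image is thus an elementary abelian $\ell$-group, which is cyclic because it is tame. $\square$

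### 4.3 The prime $\ell$.

Let $P=(1-\iota)J$ be the Prym variety of $Y\to Y/\langle\iota\rangle$. Since $\iota$ acts on $V$ as $-1$, we have $M_y=\operatorname{Hom}_G(V,P[\ell]\otimes F)$.

Let $C$ be the curve $w^2=x^\ell-x$ over $\mathbb F_\ell$. Its genus is $g_0=(\ell-1)/2$. Every exponent in $(x^\ell-x)^{g_0}$ is congruent modulo $\ell$ to one of $0,1,\dots,g_0$. So the coefficients of $x^{i\ell-j}$ vanish for $1\le i,j\le g_0$, which means that the Cartier operator of $C$ is zero. By Nygaard's theorem [Ny], $\operatorname{Jac}(C)$ is geometrically a product of supersingular elliptic curves. In particular, its $\ell$-torsion subgroup scheme is the kernel of the square of Frobenius.

**4.3.1 Theorem.** *Let $\ell$ be a uniformizer of $k$ and let $y$ be close to $a$. Then the following hold:*

1. *$P$ has good reduction over $k$, and the $\ell$-torsion of its special fibre is the kernel of the square of Frobenius.*
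2. *Inertia acts on $P[\ell]$ through a group of order dividing $\ell^2-1$.*

**Proof:** The Riemann–Hurwitz formulas for $Y$ and $Y/\langle\iota\rangle$ give
$$2\dim P=\frac n2\Big(-2+\frac{4d+4}2+r\Big)=\frac n2(\ell-1).$$
Thus
$$\dim P=\tfrac n2\,g_0.\tag{4.3.1}$$

Consider the Gauss valuation of $k(x)$. By Theorem 2.2.2 (2), $\varphi_0$ is trivial on its decomposition group. By Proposition 2.3.1 (2) and the choice of $a$, the restriction of $\varphi_D\chi_y$ to this group is a quadratic Kummer character with values in $\langle\iota\rangle$. It belongs to a unit whose residue is, up to squares, a constant multiple of $x^\ell-x$. Here the factor $x-y_r$ contributes the constant residue of $\ell^2(x-y_r)$.

Let $\mathcal Y$ be the minimal desingularization of the normalization of $\mathbb P^1_{O_k}$ in $Y$. By the above, its geometric special fibre contains $n/2$ components of multiplicity one which are birational to $C$. On each of them $\iota$ acts as the hyperelliptic involution.

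By Raynaud's theorem [BLR, 9.5/4], $\operatorname{Pic}^0_{\mathcal Y/O_k}$ is the identity component $\mathcal J^0$ of the Néron model of $J$. Pulling back to the normalizations of these components gives a homomorphism
$$\mathcal J^0_{\bar s}\longrightarrow\operatorname{Jac}(C)^{n/2}_{\bar s}$$
on the geometric special fibre. It is surjective on Lie algebras, since the induced map on $H^1$ of the structure sheaves is surjective. The involution $\iota$ acts on the target as $-1$.

Let $\mathcal A$ be the Néron model of $P$. The maps $J\to P\to J$, whose composite is $1-\iota$, extend to the Néron models. Since $\ell$ is odd, it follows that
$$\mathcal A^0_{\bar s}\longrightarrow\operatorname{Jac}(C)^{n/2}_{\bar s}$$
is surjective on Lie algebras. By (4.3.1) it is an étale isogeny. Hence $\mathcal A^0_{\bar s}$ is a supersingular abelian variety, and $P$ has good reduction. The kernel of the isogeny is étale, so its order is prime to $\ell$. The isogeny is therefore an isomorphism on $\ell$-torsion. This proves (1).

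Let $g=\dim P$ and let $X=(X_1,\dots,X_g)$ be coordinates on the formal group of $\mathcal A$. Write $X^{(\ell^2)}$ for the vector of the $X_i^{\ell^2}$. By (1),
$$[\ell](X)=R(X)\,X^{(\ell^2)}+\ell\,H(X),$$
where $R\in\mathrm{GL}_g(O_k[[X]])$ and $H(X)\equiv X$ modulo terms of degree at least $2$. If $\varpi^{\ell^2-1}=\ell$, then
$$\varpi^{-\ell^2}[\ell](\varpi Z)\equiv R(0)\,Z^{(\ell^2)}+Z\pmod\varpi .$$
The right-hand side defines a finite étale scheme of degree $\ell^{2g}$ over the residue field. By Hensel's lemma, all $\ell^{2g}$ points of $P[\ell]$ are defined over an unramified extension of $k(\varpi)$. This proves (2). $\square$

## 5 Simultaneous specialization

The argument of this section applies to all tame covers at once, because none of its estimates involves the degree.

**Proof of Theorem III:** Let $Q=\prod_{p\in S}p^m$. Consider positive multiples $t_0$ of $Q$ satisfying
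$$v_p(t_0-\theta)\le1\quad\text{for all }p\notin S,\ \theta\in\Theta,\qquad t_0>Q+\max_\theta|\theta|.\tag{5.1}$$
Among the first $X$ multiples of $Q$, the number which violate the first condition is at most
$$X\,|\Theta|\sum_{p>2|\Theta|}p^{-2}+O(\sqrt X)\ \le\ X/2+O(\sqrt X).$$
So there are infinitely many such $t_0$. Fix one.

Let $L/\mathbb Q(t)$ be as in the theorem, and let $E$ be the decomposition field of a place over $t_0$. We have to show that $E=\mathbb Q(t)$. The place gives an embedding $E\subset\mathbb Q((t-t_0))$. The field $E$ is generated by its elements which are integral over $\mathbb Z[t]$. Let
$$f=\sum_{i\ge0}c_i(t-t_0)^i,\qquad c_i\in\mathbb Q,$$
be such an element. We show that $f$ is a polynomial.

Let $p$ be a prime, let $W=W(\bar{\mathbb F}_p)$ and let $R=W[[u]]$. Here $t=t_0+p^mu$ if $p\in S$, and $t=t_0+u$ otherwise. Pull back the cover defined by $E$ to $R$, and consider the component which contains our rational point over $u=0$. We claim that it has degree one. There are three cases.

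- Let $p\notin S$, and let all $t_0-\theta$ be units at $p$. Then the cover is étale over $R$, hence split.
- Let $p\notin S$, and let $p$ divide $t_0-\theta$. This $\theta$ is unique. By Abhyankar's lemma, the component is obtained by adjoining a root $(t-\theta)^{1/b}$. The rational point shows that $t_0-\theta$ is a $b$-th power in $W$. By (5.1), $b=1$.
- Let $p\in S$. Since $m>v_p(\theta)$, each $t-\theta$ is a unit of $R[1/p]$. So the cover is étale over $R[1/p]$. The valuation of $R$ along $p$ restricts to the Gauss valuation in $t/p^m$, so the cover is tame along $p$. The component is thus obtained by adjoining a root $p^{1/b}$. Again the rational point forces $b=1$.

Since $f$ is integral over $R$, it follows that $f\in R$ for every $p$. Therefore
$$Q^ic_i\in\mathbb Z\quad\text{for all }i.$$

Over $\mathbb C$, the function $f$ is holomorphic on the disc $|t-t_0|<t_0-\max|\theta|$, which contains no branch point. The radius of this disc exceeds $Q$, so $Q^ic_i\to0$. Hence $c_i=0$ for large $i$. $\square$

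## 6 Applications to the inverse Galois problem

It remains to combine the previous sections. We first fix the specialization point, and only then choose the groups.

### 6.1 Tame realizations over $\mathbb Q$.

**Proof of Theorem I:** Let $y(t)$ and $\Theta$ be as in Section 3.3. Choose a set $S$ as in Theorem III which contains all primes up to $34\ell$. Enlarge it so that the cover of Section 2.3 is étale over $\mathbb P^1_{\mathbb Z_S}\setminus B_1$, and so that the points of $B$, the $y_i(t)$ and $\infty$ are disjoint sections over
$$T=\operatorname{Spec}\mathbb Z_S\Big[t,\prod_{\theta\in\Theta}(t-\theta)^{-1}\Big].$$

By Theorem 2.2.2 (3), for every $\Gamma_0$ the cover $Y_{y(t)}$ extends to an étale cover of the complement of these sections in $\mathbb P^1_T$. Its degree is a power of $2$, which is invertible on $T$. By the relative form of Abhyankar's lemma [SGA1, XIII.5.5], it compactifies to a smooth proper curve over $T$. So all the extensions of Corollary 3.3.1 are étale over $T$.

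Choose $m$ as in Theorem III, and so large that $y(t)$ is close to $a$ whenever $|t|\le|p|^m$, for $p=2$ and $p=\ell$. For $p\in S$, let $k$ be the completion of $\mathbb Q(t)$ at the Gauss valuation in $t/p^m$. It has uniformizer $p$ and residue field $\mathbb F_p(u)$. In particular, for $p=2$ it contains no primitive $\ell$-th root of unity. By Propositions 4.1.1 and 4.2.1 and Theorem 4.3.1, all our extensions are tame at these valuations.

Theorem III now gives one integer $t_0$ with the following property: for every pair $(\Gamma_0,V_0)$, the projective image of $G_{\mathbb Q}$ on $M=M_{y(t_0)}$ is $\mathrm{PSp}(M)$.

Let $N$ be the product of the primes which lie in $S$ or divide the numerator of some $t_0-\theta$. All the resulting number fields are unramified at the finite primes not dividing $N$. Section 4, applied with $k=\mathbb Q_p$, shows that they are tamely ramified. Their ramification indices divide $\ell$ at $2$, and they divide $\ell^2-1$ at $\ell$.

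We next bound the remaining ramification indices. For each $p\mid N$ with $p\nmid2\ell$, fix a model $\mathcal P_p$ as in Section 4.1 for the point $y(t_0)$. The components of the special fibres define finitely many discrete valuations of $\mathbb Q(x)$, all of odd residue characteristic. Their inertia groups in $\Gamma$ are procyclic. Choose generators $\gamma_1,\dots,\gamma_c$, one for each valuation.

By Lemma 1.2.1 there is an $h\ge3$ such that the quotient $\Gamma'$ of $\Gamma$ by the relations $\gamma_i^{2^h}=1$ is infinite. It has the same Frattini quotient as $\Gamma$. If $\Gamma_0$ is a quotient of $\Gamma'$, then Proposition 4.1.1 applies with this $h$. All ramification indices then divide
$$e=2^h\,\ell\,(\ell^2-1).$$

The group $\Gamma'$ is generated by $4d$ inertia involutions. By Theorem 2.2.2 (5), its open subgroups have finite abelianization. So Lemma 1.2.2 provides irreducible orthogonal representations of unbounded degree of its finite quotients. As $\ell$ is odd, their reductions modulo $\ell$ remain irreducible and orthogonal.

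Take these reductions for $V_0$. By Theorem 3.2.1, the dimensions of the corresponding spaces $M$ are unbounded. A sequence along which they increase strictly gives the fields $L_j$. $\square$

### 6.2 Unramified realizations.

**Proof of Theorem II:** The groups $\operatorname{Gal}(L_j/\mathbb Q)$ are non-abelian simple and pairwise non-isomorphic. So the Galois group of the compositum $L$ of the $L_j$ is their direct product. The normal closure of $K$ is solvable over $\mathbb Q$, hence linearly disjoint from $L$. Thus
$$\operatorname{Gal}(LK/K)\simeq\prod_j\mathrm{PSp}_{2g_j}(\mathbb F_{q_j}).$$

The polynomial $X^e+N$ is Eisenstein at every $p\mid N$, so $K$ has ramification index $e$ at these primes. Each $L_j$ is tame there, with ramification index dividing $e$. By Abhyankar's lemma, $LK/K$ is unramified at all finite places. Since $e$ is even, $K$ has no real place. $\square$
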